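# A proof of Allcock's monstrous proposal

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let G be the orbifold fundamental group of the mirror complement in Allcock's 13-dimensional ball quotient. We prove that the quotient of G by the squares of the meridians is the bimonster. The main step is a Lefschetz theorem showing that G is determined by a neighbourhood of a locus of codimension three.

## 1. Introduction

Let 𝓔 = ℤ[ω], with ω = e^{2πi/3}, and let θ = √−3. Let L be the Hermitian 𝓔-lattice of signature (13,1) with θL\* = L. (Our sign is opposite to that of [B2].) Let Y be the ball of negative lines in L⊗ℂ, and let Γ = PAut(L). A *root* is a vector of norm 3, and its *mirror* is its orthogonal complement in Y.

Let Y° be the complement of the mirrors, and put G = π₁^orb(Y°/Γ). Let N ⊂ G be the normal subgroup generated by the squares of the meridians around the mirrors. Allcock's *monstrous proposal* [A2] is the conjecture that G/N is the bimonster **B** = (𝕄×𝕄)⋊2.

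**Previous results.** Let Δ be the incidence graph of ℙ²(𝔽₃).

- Basak [B2] constructed a homomorphism ψ from the Artin group of Δ to G, sending the 26 generators to meridians.
- Allcock and Basak [AB1] proved that ψ is onto.
- They then proved [AB2] that the deflation relations of Conway and Simons [CS] hold in G/N, and that **G/N is either B or ℤ/2**.
- Looijenga [Lo] constructed a connected bimonster cover of an open subset of Y°/Γ.

Excluding ℤ/2 has remained open; see [BM, Remark 14.14] for a recent account of the conjecture. We exclude it.

**Theorem A.** *G/N is isomorphic to the bimonster. Thus ψ induces an isomorphism from the Coxeter group of Δ, modulo the deflation relations, onto G/N.*

The new ingredient is the following. Let Z₃ ⊂ Y be the union of the 10-balls orthogonal to the Eisenstein E₆ sublattices of L.

**Theorem B.** *If U is a regular neighbourhood of Z₃, then the pair (Y°, U∩Y°) is 2-connected. In particular, U∩Y° is connected and π₁(U∩Y°) → π₁(Y°) is an isomorphism.*

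Sections 3–5 prove Theorem B. Borcherds' form Φ₁₂ makes the mirror arrangement ample on every intersection of mirrors. The Lefschetz theorem therefore pushes the fundamental group into deeper and deeper intersections. We steer it into Z₃ by finding smaller ample subarrangements.

Most of these come from comparing quasi-pullbacks of Φ₁₂ along different embeddings of one lattice, a device used for other purposes in [LO]. A Lefschetz-type argument for the analogous group of cubic surfaces appears in [ABL].

Section 6 builds the bimonster cover near Z₃. The idea of this local construction is Looijenga's [Lo], and I claim no novelty for it. I give a proof in order to have exactly the statement needed. No computer calculation is used beyond the quoted literature.

## 2. Preliminaries

### 2.1. Lattices and flats

All lattices are nondegenerate Hermitian 𝓔-lattices with inner products in θ𝓔. Put M^♯ = θM\*. The group M^♯/M carries a discriminant form, and the norm of a class is defined mod 3.

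An indefinite lattice with M^♯ = M is determined by its signature [B1]. A positive definite lattice spanned by roots is an orthogonal sum of the following lattices [A3].

| lattice | real form | root lines | M^♯/M | vectors of norm < 3 in a nonzero class |
|---|---|---|---|---|
| L₁ | A₂ | 1 | 𝔽₃ | 3 of norm 1 |
| L₂ | D₄ | 4 | 𝔽₄ | 8 of norm 3/2 |
| L₃ | E₆ | 12 | 𝔽₃ | 27 of norm 2 |
| L₄ | E₈ | 40 | 0 | |

We write orthogonal sums multiplicatively, as in L₂³L₁.

A *flat* is Y or a nonempty intersection of mirrors. For a flat F, let R = R(F) be the lattice spanned by the roots orthogonal to F. Let R̄ be its primitive closure, and let K = K(F) = R^⊥. Let Z_k be the union of the flats whose root lattice contains L_k.

A *hyperplane of F* is a flat of codimension one in F. It is a *root hyperplane* if it is orthogonal to a root of K. Every root of L can be written u+v with u ∈ R̄^♯ and v ∈ K^♯. We call the root *oblique* if u ≠ 0 and v has positive norm.

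Fix a Γ-invariant family of disjoint closed horoballs, one at each cusp, each meeting only the mirrors through its centre. A *Z-cusp* is a cusp of a flat in Z₃. Let Z be the union of Z₃ and the horoballs at the Z-cusps.

Let z be a Z-cusp. The real form of z^⊥/z is a Niemeier lattice containing E₆. The roots of a Niemeier lattice have full rank, and all components have the same Coxeter number. So the root lattice of z^⊥/z is L₃⁴ or L₄³.

**Lemma 2.1.** *Let F ⊄ Z₃ be a flat.*

*(a) Let E ⊂ F∩Z₃ be a flat, and let C be a component of R(E) of rank at least 3. Either C ⊂ K(F), or C contains an oblique root. If C∩R(F) has rank at least 2, then E lies in a hyperplane of F contained in Z₃. Otherwise E lies in a root hyperplane of F.*

*(b) If dim F ≥ 2, then every Z-cusp of F is a cusp of a flat in F∩Z₃.*

*Proof.* Let C be L₃ or L₄. Let R₀ ⊂ C be spanned by roots, with 2 ≤ rank R₀ < rank C, and fix two independent roots of R₀.

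Some root r of C lies outside the span of R₀ and is orthogonal to neither of them. Indeed, these conditions exclude at most 12+12+12 of the 40 root lines of L₄, or at most 4+2+2 of the 12 root lines of L₃. Then R₀+𝓔r contains L₃.

Part (a) follows, because C is indecomposable and each of its roots is orthogonal to another.

For (b), the image of R(F) in z^⊥/z has rank at most 11. So it has less than full rank in some component C. Adjoin independent roots of C until the rank in C is at least 2, and then adjoin r as above. Lifts of these roots to z^⊥ cut out the required flat. ∎

### 2.2. Regluing and ample divisors

Let K have signature (n,1). Let R′ be positive definite of rank 13−n and rationally spanned by roots. Any anti-isometry of the discriminant forms glues R′⊕K to a copy of L, by uniqueness. The ball of K then becomes a flat.

Its hyperplanes depend on the gluing, but its automorphic forms depend only on K. We call a change of R′, or of the anti-isometry, *regluing*.

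Let F be a flat of dimension at least 2, and let D be a ℚ-divisor on F. Write D ∼ w if, for some m > 0, the divisor mD is that of a meromorphic automorphic form of weight mw for a finite-index subgroup of Aut K. If D is effective and w > 0, we call D and its support *ample*.

Let D be an ample union of hyperplanes and let E ⊂ F be a subflat. Divide the form by the linear equations of the hyperplanes containing E, with their multiplicities, and restrict to E. This *quasi-pullback* shows that the traces on E of the remaining hyperplanes form an ample divisor.

The real form of L is II₂₆,₂. Borcherds' form Φ₁₂ [Bo] has weight 12 and restricts to Y with a triple zero along each mirror and no other zeros. So if exactly ν mirrors contain F, then

  Div(F) := Σ_v m(v)·v^⊥ ∼ 4+ν.  (1)

Here v runs over the vectors of positive norm in K^♯, modulo units. The number m(v) counts the u ∈ R̄^♯ for which u+v is a root. The support of Div(F) is the union of all hyperplanes of F.

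Let f be a form defining an ample union of hyperplanes D. If f vanishes at a cusp, its leading Fourier–Jacobi coefficient is a theta function. Its divisor on the boundary abelian variety is ample, and is the trace of D. So f vanishes exactly at the cusps of D. Consequently:

  *every one-dimensional subflat of F meets D or shares a cusp with D.*  (2)

### 2.3. Deligne–Mostow flats

Every L₄ is a direct summand of L, with complement L₁₀ of signature (9,1). We use the following facts from [DM], [T] and [A1, §5]; see also [AB2].

- The Baily–Borel compactification of the 9-ball modulo Aut L₁₀ is the GIT quotient of unordered 12-tuples in ℙ¹. The cusp is the collision 6+6.
- The mirror complement gives the orbifold M₀,₁₂/S₁₂, and meridians correspond to half twists.
- The flats correspond to collision patterns (n₁,…,n_k) with Σnᵢ = 12 and nᵢ ≤ 5. The root lattice of such a flat in L₁₀ is ⊕L_{nᵢ−1}.

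The GIT quotient has Picard rank one, so its polarization is proportional to the automorphic line bundle. The flat of type (n₁,…,n_k) is modelled, up to a finite group, on (ℙ¹)^k//SL₂ with polarization 𝒪(n₁,…,n_k). This gives two sources of ample divisors.

**(DM1)** Take a graph on the parts with positive rational edge weights, symmetric in the parts of size 1, whose degree at the i-th part is nᵢ. Then the collision hyperplanes given by its edges ij with nᵢ+nⱼ < 6 form an ample divisor. The form is a power of ∏(xᵢ−xⱼ)^{weight}.

**(DM2)** If n₁ = 5, the model is a projective space. So every nonzero effective Aut K-invariant divisor is ample.

## 3. A Lefschetz lemma

A pair is *k-connected* if, up to homotopy, the larger space is obtained from the smaller by attaching cells of dimension greater than k. For k < 0 this is no condition.

Let p: Ŷ → Y be the real oriented blow-up along all proper flats, in order of increasing dimension. It is a manifold with corners with interior Y°, and p is proper and Γ-equivariant.

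For a closed subanalytic set A ⊂ Y, put Â = p⁻¹(A). This has the homotopy type of the mirror complement in a regular neighbourhood of A. We write

  c(A,A′) ≥ k  if the pair (Â, Â′) is k-connected.

All our sets can be triangulated compatibly, so excision applies. Theorem B says that c(Y,Z₃) ≥ 2.

**Lemma 3.1.** *Let A be a closed subanalytic subset of a flat F, and let ℋ be a set of hyperplanes of F. Suppose that c(E, E∩A) ≥ k+1−r for every nonempty intersection E of members of ℋ, where r is the codimension of E in F. Then c(A ∪ ⋃ℋ, A) ≥ k.*

*Proof.* Write the union as the homotopy colimit of its intersections. A j-fold intersection has r ≤ j. It therefore contributes relative cells of dimension at least (k+2−r)+(j−1) ≥ k+1. ∎

We use the Lefschetz theorem of Goresky and MacPherson [GM, Part II, Ch. 1], which needs no properness:

**(GM)** *Let X be a smooth connected variety of dimension s, and let X → ℙ^m be a morphism with finite fibres. Let X′ be the preimage of a sufficiently small δ-neighbourhood of any linear subspace of codimension t. Then (X,X′) is (s−t)-connected.*

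**Lemma 3.2.** *Let F be a flat of dimension n ≥ 2. Let D be an ample union of hyperplanes containing F∩Z₃, and put A = D ∪ (F∩Z). Then c(F,A) ≥ n−2. If every cusp of D is a Z-cusp, then c(F,A) ≥ n−1.*

*Proof.* By Lemma 2.1(b), A consists of D and the horoballs of F at some of the cusps of D. Put ε = 1 if all cusps of D occur, and ε = 2 otherwise.

Let U be an open regular neighbourhood of A in F, compatible with the flats and invariant under a neat finite-index subgroup of Aut K. A *stratum* is a flat minus its proper subflats.

*Step 1: for each stratum Σ ⊂ F of dimension s, the pair (Σ, Σ∩U) is (s−ε)-connected.*

We may assume Σ ⊄ D. The quotient of Σ by its stabilizer in the neat group is a smooth quasi-projective variety. A power of the form defining D is a hyperplane section in a Baily–Borel embedding of it.

If ε = 1, the sets Σ∩U, as U and the horoballs shrink, are cofinal with the neighbourhoods in (GM) and have constant homotopy type. The claim follows.

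If ε = 2, we must also compare U with the larger neighbourhood that includes the remaining horoballs at cusps of D. In such a horoball, Σ is the product of a half-plane and a covering of a Zariski open subset of an abelian variety of dimension s−1. The trace of D on this abelian variety is ample. By (GM), adding the horoball attaches only cells of dimension at least s−1. The claim follows again.

*Step 2: add the strata to U in order of increasing codimension in F.*

Let Σ have codimension e in F and d in Y. Over a tubular neighbourhood of Σ in F, the space F̂ is a bundle over Σ. Its fibre M has the homotopy type of the complement of a central arrangement in ℂ^d.

The part lying over F∖Σ is a subbundle. Its fibre M′ is equivalent to the part of that complement in a conical neighbourhood of ℂ^e∖{0}. Projectivizing and applying (GM) shows that (M,M′) is (e−1)-connected.

Before Σ is added, we already have this subbundle and the whole bundle over Σ∩U. By Step 1, adding Σ attaches cells of dimension at least (s−ε+1)+e = n−ε+1. ∎

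**Lemma 3.3.** *c(Z,Z₃) ≥ 2.*

*Proof.* In the horoball at a Z-cusp z, the arrangement is a half-plane times a product of three or four affine arrangements, one for each root component of z^⊥/z. A point lies in Z₃ exactly when one of its coordinates lies in a certain nonempty union of flats of that factor. The pair in question is therefore a product of at least three 0-connected pairs. Such a product is 2-connected. ∎

## 4. Ample subarrangements

Let F ⊄ Z₃ be a flat, so that R = L₂^a L₁^b. Then R̄/R = C₂⊕C₃ for self-orthogonal codes C₂ ⊂ 𝔽₄^a and C₃ ⊂ 𝔽₃^b.

Since R̄ has no new roots, the nonzero weights of C₂ are even and at least 4. Those of C₃ are divisible by 3 and at least 6. Put

  η = dim C₂,  γ = dim C₃,  κ(F) = max(η, γ−2).

The numbers η and γ cannot both be positive, since rank R ≤ 13.

The lattice K has rank 14−2a−b and discriminant group 𝔽₄^{a−2η} ⊕ 𝔽₃^{b−2γ}. Hence

  3a+b ≤ 14+2η  and  a+b ≤ 7+γ.  (3)

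A hyperplane of F not contained in Z₃ arises in one of two ways:

- an orthogonal L₁ is added, which fixes η and raises γ by at most 1;
- an L₁ is enlarged to L₂, which fixes γ and raises η by at most 1.

Call the hyperplane a *jump* if κ increases. Hyperplanes contained in Z₃ are not jumps.

Every flat with κ ≥ 1 is a jump in a larger flat, which we call a *parent*. To obtain one, delete an L₁ in the support of C₃, or shrink an L₂ in the support of C₂ to an L₁.

If γ = 1, then b ≥ 6. If γ = 2, each coordinate in the support vanishes on exactly one of the four lines of C₃, so b ≥ 8. With (3), this gives 2a+b ≤ 10 whenever κ = 0. Passing to parents, we get

  dim F ≥ 3−κ(F).  (4)

An *adapted divisor* on F is an ample union of non-jump hyperplanes that contains F∩Z₃. Call F *exceptional* if η = γ = 0 and R is one of

  L₂³L₁,  L₂³L₁²,  L₂³L₁³,  L₂⁴L₁.

**Proposition 4.1.** *Every non-exceptional flat F ⊄ Z₃ with κ(F) ≤ 2 and dim F ≥ 2 has an adapted divisor.*

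*Proof.* If F has no jumps, use Div(F). If κ = 0 and F has a jump, then either γ = 2, or γ = 0 with a ≥ 3 and b ≥ 1. By (3), the non-exceptional possibilities are Cases 1–4 below.

**Case 1: γ = 2 and R = L₁⁸ or L₂L₁⁸.**

First let R = L₁⁸. The coordinates of C₃ fall into four proportional pairs. So C₃^⊥ has no word of weight 1, and has four words e₁,…,e₄ of weight 2, up to sign. These form an orthogonal basis of C₃^⊥/C₃.

Up to sign there are twelve classes of norm 2, namely the eᵢ and the sums ±e₁±e₂±e₃±e₄. They fall into three orthogonal frames, the first being {eᵢ}.

Let Aⱼ be the sum of the hyperplanes v^⊥, where v ∈ K^♯ has norm 1 and is glued to a class in the j-th frame. Then A₁ ⊂ Z₃. Call a root r of K *ordinary* if r/θ ∉ K^♯, and let O be the sum of the hyperplanes of the ordinary roots. Formula (1) reads

  O + (A₁+A₂+A₃) + 9A₁ ∼ 12.

Regluing by isometries that permute the frames replaces 9A₁ by 9A₂ or 9A₃. Hence Aᵢ−Aⱼ ∼ 0, and O+12A₁ is ample.

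This divisor contains no jump, since a jump adds a root r that occurs in a glue word, which forces r/θ ∈ K^♯. It contains F∩Z₃ by Lemma 2.1(a), since oblique roots give hyperplanes of A₁ and the roots of any L₃ or L₄ in K are ordinary.

For R = L₂L₁⁸, take the quasi-pullback of O+12A₁. A trace not contained in Z₃ would have root lattice L₂L₁⁹, with the ninth root ordinary. It would then have γ = 2, contrary to (3). So all traces lie in Z₃. They cover F∩Z₃ by the preceding paragraph, because an L₃ has a root outside the given L₂.

**Case 2: γ = 2 and R = L₁⁹.**

Here K has rank 5 and K = θK^♯. So the roots of K are the vectors θv with v ∈ K^♯ of norm 1, and K contains no L₂. Let T be the sum of all root hyperplanes.

By Witt cancellation, the discriminant form does not depend on the code. We may therefore reglue using the code spanned by 111111000 and 000222111. Its dual has words of weight 2 but none of weight 1.

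Average (1) over all such gluings. By Witt's theorem, the result is (1+α)T ∼ 13 with α > 0. So T ∼ w for some w < 13.

In the original gluing, Div(F)−T ∼ 13−w is therefore ample. Its hyperplanes are those given by oblique roots. These are not jumps, and they cover F∩Z₃ by Lemma 2.1(a).

**Case 3: η = γ = 0 and R = L₂³L₁⁴.**

Here K has rank 4. At the prime 3 we have K = θK^♯. At the prime 2, K is the sum of a unimodular lattice of rank 1 and a 2-modular lattice of rank 3. We list the vectors v that contribute to (1).

- Those of norm 1 have trivial 2-class, and those of norm 3 are their multiples by θ. Every class of norm 2 in 𝔽₃⁴ has weight 2. So their total contribution A is independent of the gluing, and A ⊂ Z₃.
- Those of norm 3/2 have trivial 3-class. They equal θx with x ∈ K^♯ of norm 1/2.
- Those of norm 2 have trivial 2-class. Having even norm, they equal 2x with x ∈ K^♯ of norm 1/2.
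- The rest have norm 1/2.

A vector x of norm 1/2 is glued to a non-isotropic class of 𝔽₄³ and a class of norm 1 of 𝔽₃⁴. Up to scalars, the former fall into four orthonormal frames and the latter into three. Number the coordinate frames 1.

Let Qᵢⱼ be the sum of the x^⊥ whose classes lie in frames i and j. Regluing makes any pair (i,j) the coordinate frames, so

  A + 3Σ_k Q_{kj} + 8Σ_l Q_{il} + 24Qᵢⱼ ∼ 20  for all i, j.

The 12×12 matrix of coefficients of the Q's is positive definite and has constant row sums. Hence all differences Qᵢⱼ−Q_{kl} are ∼ 0, and

  A + 8Σ_l Q_{1l} + 36Q₁₁ ∼ 20.

The support of this divisor consists of all hyperplanes of F contained in Z₃, and it includes all root hyperplanes. It is adapted by Lemma 2.1(a).

**Case 4: η = γ = 0 and R = L₂⁴L₁².**

Here K has rank 4 and all its inner products are divisible by 2. So K has no roots, and no v of norm 1 or 3 contributes to (1).

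Write Div(F) = A+B, where A comes from the v of norm 2 and B from those of norms 3/2 and 1/2. The support of B consists of all hyperplanes of F contained in Z₃. By Lemma 2.1(a), it equals F∩Z₃.

Every class of norm 1 in 𝔽₃² has weight 1, so A is independent of the gluing with R. Hence B−B̄ ∼ 0, where B̄ is the average of B over all gluings with R. The divisor B̄ is Aut K-invariant.

Halve the form on K. The resulting lattice has the anisotropic plane over 𝔽₃ as its discriminant form, so it glues with L₄²L₁². Thus it is the lattice of the Deligne–Mostow flat (5,2,2,1,1,1).

In particular, the halved lattice has a root r. In the original scale, r/2 ∈ K^♯ has norm 3/2, and it contributes to B for a suitable gluing. So B̄ ≠ 0. By (DM2), B̄ is ample, and hence so is B.

**Case 5: η = 1 and dim F ≥ 3.**

Here R̄ = R₀⊕R₁, where R₀ is L₂⁴ glued by a word of weight 4, and R₁ is 0, L₁, L₁² or L₂. Put K₀ = R₀^⊥.

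The lattice R₀^♯ has no nonzero vector of norm less than 3. So all hyperplanes of F come from roots of K₀. Each enlarges R₁ to a root lattice R₁′ ⊂ K₀ of rank at most 3.

The discriminant form of R₀ is a Hermitian plane over 𝔽₄. We may therefore reglue K₀ with L₄L₂². This makes F a Deligne–Mostow flat (3,3,π), with π as in the table below.

The non-jump hyperplanes of F are exactly the collisions within π. Indeed, K₀^♯/K₀ is a 2-group, so a hyperplane is a jump exactly when the span of R₁′ contains a vector of K₀^♯∖K₀. A collision involving one of the first two triples supplies such a vector. For a collision within π, such a vector would give a nonzero glue word on at most three L₂'s, which is impossible.

Apply (DM1), joining the first two triples by an edge of weight 3 and using the following graph on π.

| R₁ | π | graph on π | resulting ample divisor |
|---|---|---|---|
| 0 | (1⁶) | all edges, weight 1/5 | all non-jumps |
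| L₁ | (2,1⁴) | edges 2–1 of weight 1/2, edges 1–1 of weight 1/6 | all non-jumps |
| L₁² | (2,2,1,1) | edge 2–2 of weight 2, edge 1–1 of weight 1 | all root hyperplanes |
| L₂ | (3,1,1,1) | edges 3–1 of weight 1 | all hyperplanes in Z₃ |

In the first three rows, the divisor contains all root hyperplanes and all hyperplanes in Z₃. So it contains F∩Z₃.

In the last row, K has rank 4 and discriminant group 𝔽₄³. It contains no L₃, since L₃ is unimodular at 2. So Lemma 2.1(a) again shows that the divisor contains F∩Z₃.

**Case 6: the remaining flats.**

These have κ ≥ 1 and a non-exceptional parent. (If η = 1, then R is L₂⁴L₁³ or L₂⁵L₁, and the parent belongs to Case 3 or 4.)

By induction on κ, the parent has an adapted divisor D. Since F is a jump, F ⊄ D. So D∩F is ample and contains F∩Z₃.

Each hyperplane of D∩F is a hyperplane in a non-jump hyperplane of the parent. It therefore lies in Z₃ or has κ at most κ(F). So D∩F is adapted. ∎

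## 5. Proof of Theorem B

**Proposition 5.1.** *Every flat F ⊄ Z₃ satisfies c(F, F∩Z) ≥ 2−κ(F).*

*Proof.* We use induction on n = dim F, and may assume that κ = κ(F) ≤ 2.

If n ≤ 1, then n = 1 and κ = 2 by (4). A parent of F has an adapted divisor, which lies in Z₃ by (4). By (2), F meets Z, as required.

Let n ≥ 2. It suffices to find a set ℋ of non-jump hyperplanes such that

  A = (F∩Z) ∪ ⋃ℋ  satisfies  c(F,A) ≥ 2−κ.  (5)

Indeed, an intersection E of members of ℋ, of codimension r, lies in Z₃ or has κ(E) ≤ κ+r−1. The induction hypothesis and Lemma 3.1 then give c(A, F∩Z) ≥ 2−κ.

Suppose F is not exceptional, and take for ℋ an adapted divisor. If n ≥ 4−κ, then (5) is the first assertion of Lemma 3.2. If n = 3−κ, the divisor lies in Z₃ by (4), and (5) is the second assertion.

Now suppose F is exceptional, so that κ = 0 and n ≥ 4. Apply Lemma 3.2 to the union of all hyperplanes of F. By Lemma 3.1, (5) then follows once we show that

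  c(E, E∩A) ≥ 3−r  (6)

for every intersection E, of codimension r ≤ 3, of hyperplanes not contained in A. We may assume E ⊄ A.

*The cases R = L₂³L₁ and R = L₂³L₁².* Here n ≥ 5. Let ℋ consist of all non-jumps, and let D be their union. It includes all root hyperplanes, so it contains F∩Z₃.

A jump H belongs to one of the first two rows of the table in Case 5. We claim that D∩H is the union of all non-jump hyperplanes of H.

A trace of a member of ℋ lies in Z₃ or has κ ≤ 1, so it is not a jump of H. Conversely, a hyperplane of H that lies in Z₃, or is a root hyperplane, lies in D. Any other non-jump of H enlarges the second L₁. The hyperplane of F that makes the same enlargement is not a jump, since otherwise the intersection would have η = 2. This proves the claim.

So D∩H is ample, and therefore D∩E is ample. Lemma 3.2 gives c(E, E∩A) ≥ n−r−2 ≥ 3−r.

*The cases R = L₂³L₁³ and R = L₂⁴L₁.* Here n = 4. Let ℋ consist of the root hyperplanes in the first case, and let it be empty in the second.

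A hyperplane H ⊄ A belongs to Case 4, or to the third row of the table (first case), or to the fourth row (second case). Let D_H be the adapted divisor constructed there.

The trace on H of a member of ℋ is a root hyperplane of H or lies in Z₃. Flats in Case 4 have no root hyperplanes. Hence in every case

  H∩A = D_H ∪ (H∩Z).

Every cusp of D_H is a Z-cusp. This is clear when D_H ⊂ Z₃. In the third row, the only cusp type on a 1–1 hyperplane is (3,3 | 2,2,1,1). Such a cusp also lies on a 2–2 hyperplane, which is contained in Z₃.

For r = 1, 2, the second assertion of Lemma 3.2, applied to D_H∩E, gives (6). For r = 3, (6) follows from (2). ∎

Taking F = Y gives c(Y,Z) ≥ 2. With Lemma 3.3, this gives c(Y,Z₃) ≥ 2 and proves Theorem B.

## 6. The bimonster cover near Z₃

**Proposition 6.1.** *There is a surjection π₁^orb(Ẑ₃/Γ) → **B** that sends a meridian to an involution.*

We construct the corresponding Γ-equivariant **B**-torsor first on Ẑ₄, and then on Ẑ₃.

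### 6.1. The bimonster

We quote the following from [ATLAS, pp. 232–233] and [CNS]. The group **B** is generated by sixteen involutions a, bᵢ, cᵢ, dᵢ, eᵢ, fᵢ (i = 1,2,3). They satisfy the Coxeter relations of the diagram Y₅₅₅, whose arms are a–bᵢ–cᵢ–dᵢ–eᵢ–fᵢ. Each subdiagram Y₅₅₁ generates O₁₀⁻(2):2, the full orthogonal group of a quadratic space V = 𝔽₂¹⁰.

Let s₁,…,s₁₁ be the Coxeter generators of S₁₂, and let w₀ be the permutation k ↦ 13−k. For i ≠ j, let ιᵢⱼ: S₁₂ → **B** send s₁,…,s₁₁ to fᵢ,…,bᵢ,a,bⱼ,…,fⱼ. This map is injective, since otherwise all sixteen generators would coincide.

The nodes of Y₅₅₁ act on V as transvections. To see this, note that they are conjugate and generate, so they lie outside the simple subgroup. Thus [V,f₁] has odd dimension, at most 5. The node f₁ commutes with an alternating group A₁₀, which acts trivially on any 𝔽₂-space of dimension at most 5. If dim [V,f₁] ≥ 3, this A₁₀ would act trivially on each factor of the series 0 ⊂ [V,f₁] ⊂ V^{f₁} ⊂ V. It would then act trivially on V, which is absurd.

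Hence V is the 𝔽₂-space on the nodes of Y₅₅₁, with the adjacency pairing, modulo its radical.

Let {i,j,k} = {1,2,3}. The element w₀ adds Σ_t min(t,12−t)·s_t to the vector b_k. Mod 2 this sum is s₁+s₃+⋯+s₁₁, which lies in the radical. So ιᵢⱼ(w₀) commutes with b_k.

Conjugation by ιᵢⱼ(w₀) therefore exchanges arms i and j and fixes arm k. Since **B** has trivial centre, these three elements generate an S₃ that permutes the arms.

### 6.2. The torsor on Ẑ₄

For a Lorentzian lattice M, let 𝒞(M) be the set of negative vectors of M⊗ℂ orthogonal to no root. For definite M, drop the word "negative". Put J(M) = π₁^orb(𝒞(M)/Aut M).

We work with these cones instead of their projectivizations. This extends each fundamental group by a central subgroup, which every surjection to **B** kills.

Write L = Λ₁⊕Λ₂⊕Λ₃⊕H₀, with Λᵢ ≅ L₄ and H₀ the hyperbolic cell. Let τᵢⱼ exchange Λᵢ and Λⱼ. Take the base point (εu,εu,εu,h), with h generic and ε small. Put

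  Pᵢ = J(Λᵢ),  J₀ = J(H₀),  Jᵢ = J(Λᵢ⊕H₀),  Jᵢⱼ = J(Λᵢ⊕Λⱼ⊕H₀).

Each Pᵢ is the five-strand braid group [OS].

A mirror meeting Λ₃^⊥ has its root in Λ₃ or orthogonal to Λ₃. So the nerve of the covering of Z₄ by 9-balls is the complex of sets of one, two or three orthogonal L₄'s. By uniqueness of the complements, Aut L is flag-transitive on this complex.

By van Kampen's theorem, the group of Ẑ₄ is the colimit of the triangle of groups with vertex groups

  P₃×J₁₂,  ((P₂×P₃)⋊⟨τ₂₃⟩)×J₁,  ((P₁×P₂×P₃)⋊S₃)×J₀,  (7)

amalgamated along the evident subgroups.

Let μᵢⱼ: Jᵢⱼ → S₁₂ be the action on the twelve points. The base configuration consists of two clusters of five points and two single points.

The element τᵢⱼ acts on it as a Möbius involution exchanging the clusters. It also exchanges the single points. Otherwise the four positions would be nearly harmonic, which is false for generic h and small ε.

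We may therefore label the points, in the same way for all ordered pairs (i,j), so that

  μᵢⱼ(Pᵢ) = Sym{1,…,5}  and  μᵢⱼ(τᵢⱼ) = w₀.

Since Jᵢ commutes with Pⱼ, its image fixes 8,…,12. Its meridians give all of Sym{1,…,7}. Likewise J₀ maps to Sym{6,7}.

Define ρ = ιᵢⱼ∘μᵢⱼ on Jᵢⱼ. This does not depend on the order of i and j. Its restriction to Jᵢ does not depend on j, because ιᵢⱼ and ι_{ik} agree on Sym{1,…,7}. We have

  ρ(Pᵢ) = ⟨cᵢ,…,fᵢ⟩,  ρ(J₀) = ⟨a⟩,  ρ(Jᵢ) = ⟨a,bᵢ,…,fᵢ⟩,  ρ(τᵢⱼ) = ιᵢⱼ(w₀).

By the Coxeter relations and §6.1, ρ defines compatible homomorphisms on the three groups (7). The resulting homomorphism is onto **B**. This gives the torsor on Ẑ₄.

### 6.3. Flats with root lattice L₃^k

**Lemma 6.2.**

*(a) If R(F) = L₃², then c(F, F∩Z₄) ≥ 1.*

*(b) If R(F) = L₃³, then F meets Z₄.*

*(c) Every L₃ ⊂ L lies in an L₄.*

*Proof.* (a) All hyperplanes of F are root hyperplanes. Those given by oblique roots are the v^⊥ with v ∈ K^♯ of norm 1, and they lie in Z₄.

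Away from these, F̂ is equivalent to a bundle over the open stratum F°. So it suffices to show that (F°, F°∩U) is 1-connected, for a regular neighbourhood U of F∩Z₄.

Reglue with L₄L₁². Then F becomes the Deligne–Mostow flat (2,2,1⁸), and the v^⊥ become the 2–2 collisions. The open Deligne–Mostow stratum is the complement of a divisor in F°, so its fundamental group surjects onto that of F°.

The orbifold group of that stratum is generated by three kinds of loop: the half twist of the two double points, the half twists of the single points, and a loop of one single point around one double point. All of these can be performed with the double points close together. So the preimage of a neighbourhood of the 2–2 divisor is connected and carries π₁(F°).

The other maximal flats of F∩Z₄ have type (5,2,2,1,1,1), and they meet the 2–2 hyperplanes. This proves (a).

(b) Suppose first that R is primitive, and reglue with L₄L₃L₁². A 4–1 collision in the flat (4,2,2,1⁴) gives a vector v ∈ K^♯ of norm 1. The only classes of norm 2 in R^♯/R are the coordinate classes. So in the original gluing, v enlarges an L₃ to L₄.

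Otherwise R is glued by a word of weight 3, and we reglue with L₄²L₁. Colliding the five single points of (5,2,1⁵) shows that K contains an L₄.

(c) The flat of the given L₃ has a cusp, which is a Z-cusp. A second root component there gives an orthogonal L₃. By (a), the flat meets Z₄.

So the given L₃ lies in an L₄ or is orthogonal to one. In the second case it defines a flat of type (4,1⁸), and a 4–1 collision enlarges it to an L₄. ∎

### 6.4. Extension over one 10-ball

By Lemma 6.2(c), all L₃'s are equivalent under Aut L. Fix R ≅ L₃ in Λ₃, with flat F and complement K = L₁⊕L₁₀.

Choose u and the labels so that ρ maps the local braid group Π_R of R onto ⟨d₃,e₃,f₃⟩. This group commutes with the subgroup generated by the diagram Y₅₅₁ consisting of a, b₃ and the first two arms.

We quote the following from [ACT]. The orbifold F°/PAut K is the moduli space of smooth cubic threefolds. The *chordal* hyperplanes are those with root lattice L₄. Their complement parametrizes the stable cubics, and the remaining hyperplanes give the discriminant. Along a generic codimension-two flat, the cubic has two nodes if the local braid group is abelian, and an A₂ singularity otherwise.

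The monodromy on H³(X,𝔽₂) ≅ 𝔽₂¹⁰, for X a smooth cubic, preserves a nondegenerate quadratic form [Be]. By Picard–Lefschetz theory, nodal meridians act as transvections. At an A₂ singularity, the two vanishing cycles pair to 1.

Let Aut⁺K be the subgroup acting trivially on K^♯/K, and put Π = π₁^orb(𝒞(K)/Aut⁺K). Let σ be the monodromy of Π on H³(X,𝔽₂).

Away from the chordal hyperplanes, the orbifold group of F̂ is a central quotient of Π×Π_R. Let Π_∂ be the analogue of Π for the part of 𝒞(K) near F∩Z₄. The homomorphism ρ is defined on Π_∂×Π_R.

**Claim.** *There is an isomorphism φ from the orthogonal group of H³(X,𝔽₂) to ⟨Y₅₅₁⟩ ⊂ **B** such that φ∘σ = ρ on Π_∂.*

*Proof.* The maximal flats of F∩Z₄ come from L₄'s that contain R or are orthogonal to R. Any set of them with a common point is equivalent, under the stabilizer of R, to a subset of {Λ₁,Λ₂,Λ₃}. (If none of them contains R, use a 4–1 collision in (4,1⁸) or (5,4,1,1,1).)

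So the neighbourhood has connected quotient. Since τ₁₂ ∈ J₁₂, the group Π_∂ is generated by the groups attached to Λ₃ and Λ₂, namely

  Π₁ = ℤ×J₁₂  and  Π₂ = P₂×J′.

Here ℤ is generated by the loop around the chordal hyperplane. The group J′ is a central extension of the orbifold group of the stratum (4,1⁸).

Under ρ, the factor ℤ maps into the centralizer of S₄ in S₅, which is trivial. So ρ is given on Π₁ and Π₂ by their permutation actions:

  Π₁ → S₁₂ = ⟨f₁,…,b₁,a,b₂,…,f₂⟩,

  Π₂ → S₅×S₈ = ⟨c₂,…,f₂⟩ × ⟨f₁,…,b₁,a,b₃⟩.

Both kernels are normally generated by central elements and squares of nodal meridians. The monodromy σ kills the squares.

The vanishing cycles of the standard meridians have Gram matrix A₁₁, respectively A₄⊕A₇, mod 2. Both matrices have rank 10, so in each case the cycles span H³(X,𝔽₂). A central element fixes each of these cycles, so σ kills it too.

Thus σ factors through S₁₂ and through S₅×S₈. The two factorizations agree on S₅×S₇, the image of P₂×J₁. So each node of Y₅₅₁ receives a vector in H³(X,𝔽₂).

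These vectors pair according to the diagram, except possibly for the pair b₂, b₃. But the radical of A₁₁ gives b₂ = f₁+d₁+b₁+d₂+f₂, and the right side is orthogonal to b₃. So all pairings are correct, and §6.1 provides φ. ∎

The homomorphism (φ∘σ)×ρ on Π×Π_R agrees with ρ on the overlap. In particular it kills the central kernel. By van Kampen's theorem, the torsor extends over F̂, equivariantly for the stabilizer of F. Transport this extension by Γ to all 10-balls in Z₃.

### 6.5. Gluing

Two distinct 10-balls that meet do so either inside Z₄ or in a flat with root lattice L₃². In the second case, their torsors are already identified over the part of that flat lying in Z₄. By Lemma 6.2(a), this identification extends uniquely over the whole intersection.

A triple intersection is connected and meets Z₄, by Lemma 6.2(b). The cocycle condition holds over that part, and hence over the whole intersection.

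The torsors therefore glue to a torsor on Ẑ₃. It is Γ-equivariant because the identifications are unique. This proves Proposition 6.1. ∎

## 7. Proof of Theorem A

By Theorem B, the map π₁^orb(Ẑ₃/Γ) → G is an isomorphism. Proposition 6.1 therefore gives a surjection G → **B** that sends a meridian to an involution. All meridians are conjugate, since Γ is transitive on mirrors [A2]. So G/N surjects onto **B**.

By [AB1], [AB2] and [CS], ψ induces a surjection onto G/N from the Coxeter group of Δ modulo the deflation relations, and that group is **B**. Since **B** is finite, both surjections are isomorphisms. ∎
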